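# Mass transportation on real analytic sub-Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Monge problem for the squared sub-Riemannian distance has a unique solution on every complete real analytic sub-Riemannian manifold, provided the initial measure is absolutely continuous. Nothing is assumed about the dimension, the rank, the step or the singular geodesics, so all Carnot groups are covered. Almost all the mass travels along normal geodesics. Hence these spaces are essentially non-branching, although their geodesics may branch.

## Introduction

Let $\mu,\nu$ be probability measures on a manifold $M$ and let $c$ be a cost. Monge's problem is to minimize $\int c(x,T(x))\,d\mu$ over the maps with $T_\sharp\mu=\nu$. In Kantorovich's relaxation one minimizes $\int c\,d\alpha$ over the plans $\alpha$ with marginals $\mu$ and $\nu$. Optimal plans exist, and the question is whether they are carried by a graph [Vi08]. For the squared distance, this was settled by Brenier [Br91] in Euclidean space and by McCann [Mc01] on Riemannian manifolds.

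Here $M$ is a connected real analytic manifold of dimension $n$, and $X=(X^1,\dots,X^m)$ are analytic vector fields satisfying Hörmander's condition. A horizontal path solves $\dot\gamma=v\cdot X(\gamma)$ for a control $v\in L^2$. The distance $d_{SR}$ is the infimum of $\int|v|$ over paths with given endpoints. By Grauert's embedding theorem, every totally nonholonomic analytic distribution with an analytic metric arises in this way. A minimizing geodesic is *normal* if it is the projection of a trajectory of the Hamiltonian $\frac12|\langle p,X\rangle|^2$, and it is then analytic. The other minimizing geodesics are *singular*, that is, critical points of the end-point map.

Ambrosio and Rigot [AR04] solved the Monge problem in the Heisenberg group. Agrachev and Lee [AL09] and Figalli and Rifford [FR10] solved it when $d_{SR}$ is locally Lipschitz off the diagonal, a property that singular minimizers can destroy. Badreddine [Ba19] allowed such minimizers for analytic structures of rank two in dimension four satisfying a growth condition. The singular curves are then the orbits of one vector field, and the contraction argument of Cavalletti and Huesmann [CH15] applies. In higher step the general problem has remained open; see [BR19, HZ26]. One difficulty is that minimizers of analytic structures can be non-smooth [C+25] and can branch, even in Carnot groups [RSS26].

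Our main result settles the analytic case.

**Theorem 1.** *Let $(M,d_{SR})$ be a complete real analytic sub-Riemannian manifold. Let $\mu,\nu$ be probability measures with finite transport cost for $d_{SR}^2$, and assume that $\mu$ is absolutely continuous with respect to the Lebesgue measure. Then there is a unique optimal plan, and it is induced by a map $T$. For $\mu$-almost every $x$, exactly one minimizing geodesic joins $x$ to $T(x)$, and it is normal.*

Analytic curves do not branch. So $(M,d_{SR})$, with any smooth volume, is essentially non-branching in the sense of [RS14].

The proof does not establish that Kantorovich potentials are differentiable. It gives a second-order lower bound in coordinates weighted along the geodesic. As in Rifford's work [Ri23], we study the geodesics at points where the potential is touched from below. We also borrow the finiteness of ideals of Taylor coefficients [FY97], the use of analyticity to bound Jacobians [BR20], approximation by solutions of a linear equation [Ca89], and square functions estimated along lines [Do85, CLY22].

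Section 1 reduces the theorem to two propositions, proved in Sections 2 and 3. Section 4 concludes. The appendix collects facts on supersolutions.

## 1. Strategy of proof

Let $c=d_{SR}^2/2$. Fix a compact set $Z$, a continuous function $u_0$ on $Z$, and set
$$u(x)=\min_{z\in Z}\{u_0(z)+c(x,z)\}.$$
This function is locally Lipschitz for $d_{SR}$. A *calibrated geodesic* at $x$ is a minimizing geodesic $\gamma:[-1,0]\to M$ from a minimizing $z$ to $x$. For $\tau\le1$, its restriction to $[-\tau,0]$ minimizes
$$\tfrac12\int_{-\tau}^0|v|^2\,dt-u(\gamma(0))\tag{1}$$
among paths with the same initial point.

**Systems.** A *system* is an $m$-tuple $Y_t$ of vector fields, analytic in $(t,x)$, with paths $\dot x=v\cdot Y_t(x)$. Let $P^v_t$ be the flow of a control $v$ from time $0$, and let $Y^v_t=(P^v_t)^*Y_t$. The paths with control $v+w$ are the curves $P^v_t(y(t))$ with $\dot y=w\cdot Y^v_t(y)$.

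Let $\psi$ be $C^2$ near $x$. The equation $v(t)=Y^v_t\psi(x)$ has a unique solution near $t=0$. It is the control of the Hamiltonian trajectory through $d\psi(x)$, and we call it the *normal control* of $\psi$ at $x$. The *kernel* of $\psi$ at $x$ along $v$ is the matrix
$$B(t,t')=\big(Y^{v,i}_tY^{v,i'}_{t'}\psi(x)\big)_{i,i'}.$$
Unless stated otherwise, $v$ is the normal control. The second variation of (1), with $\psi$ in place of $u$, is then $I-\mathbf B_\tau$, where
$$\langle\mathbf B_\tau w,w\rangle=2\iint_{-\tau<t<t'<0}w(t)\cdot B(t,t')w(t').$$
If $u-\psi$ has a local minimum at $x$, a calibrated geodesic at $x$ locally minimizes this functional. Therefore
$$u-\psi\text{ has a local minimum at }x\quad\Longrightarrow\quad I-\mathbf B_\tau\ge0.\tag{2}$$

**Gauge changes.** Let $\phi$ be analytic, and let $\phi_t$ solve $\partial_t\phi_t+\frac12|Y_t\phi_t|^2=0$ with $\phi_0=\phi$. Let $T^\phi_t(x)=P^v_t(x)$, where $v$ is the normal control of $\phi$ at $x$, and set
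$$Y[\phi]_t=(T^\phi_t)^*Y_t.$$
The substitution $x=T^\phi_t(y)$, $v=w+Y_t\phi_t(x)$ turns paths of $Y$ into paths of $Y[\phi]$, and $\frac12|v|^2=\frac12|w|^2+\frac d{dt}\phi_t(x)$. So problem (1) for $(Y,u)$ is equivalent to problem (1) for $(Y[\phi],u-\phi)$. Also $Y[\phi][\phi']=Y[\phi+\phi']$.

**Orders.** Let $v$ be analytic. A smooth function $g$ has *order $\ge d$* at $(x,v)$ if $Y^v_{t_1}\cdots Y^v_{t_j}g(x)=0$ for $0\le j<d$ and all times. By analyticity, it suffices to check ordered times in a short interval. By the Volterra expansion, the condition is thus equivalent to $g(\gamma(0))=O(\|w\|_{L^1}^d)$ for the paths $\gamma$ with control $v+w$ issued from $P^v_{-\tau}(x)$. By Gronwall's lemma, this last property is gauge invariant.

We use the following classical facts [Be96, Je14]. Consider the iterated brackets of the fields $\partial_t^jY^{v,i}_t|_{t=0}$.

- At $x$, the brackets of length $\le d$ span the annihilator of the differentials of the functions of order $>d$. This span is therefore gauge invariant.
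- Under Hörmander's condition, choose brackets $W_1,\dots,W_n$, of lengths $d_1,\dots,d_n$, forming a basis at $x$, with $\sum d_a$ as small as possible. We call this a *minimal basis*, and we call $\sum d_a$ the *degree* of $(x,v)$.
- The coordinates $y\mapsto\exp(\sum y_aW_a)(x)$ are privileged. This means that the order of a function is the lowest weight in its Taylor series, where $y_a$ has weight $d_a$. If $\partial_a$ is given weight $-d_a$, all terms of $Y^v_t$ have weight $\ge-1$.

We write $\|y\|=\max|y_a|^{1/d_a}$ and $\lambda_s(y)=(s^{d_a}y_a)_a$.

**Definition 1.** A point $x$ is *regular* if there are a smooth function $\phi$, with normal control $v$ at $x$, and smooth functions $y_a$ of orders $\ge d_a\geq 1$ at $(x,v)$, such that $u(x)=\phi(x)$ and $u-\phi\ge-C\|y\|^2$ near $x$.

This notion is gauge invariant. Theorem 1 follows from the next two statements.

**Proposition 1.** *At a regular point there is only one calibrated geodesic, and it is normal.*

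**Proposition 2.** *A compact set without regular points has measure zero.*

For Proposition 2, we blow up the compact set and choose a blow-up in which a geodesic has the least possible degree. Minimality confines the nearby geodesics to a finite-dimensional family. A Jacobian estimate then shows that $u$, minus a suitable polynomial, is almost superharmonic at small scales. A Calderón–Zygmund argument finally produces a regular point.

## 2. Proof of Proposition 1

Let $\phi,v,y_a$ be as in Definition 1. By completeness, the normal geodesic with control $v$ is defined on $[-1,0]$. Let $\gamma$ be calibrated at $x$, with control $v+w$. Suppose that $w=0$ on $[-\tau_0,0]$, where $0\le\tau_0<1$.

For $\tau$ slightly larger than $\tau_0$, the path with control $v$ issued from $\gamma(-\tau)$ ends at $x'=(P^v_{-\tau})^{-1}\gamma(-\tau)$. By (1), with norms taken on $[-\tau,0]$,
$$\tfrac12\|w\|_{L^2}^2+\langle v,w\rangle\le u(x)-u(x')\le\phi(x)-\phi(x')+C\|y(x')\|^2.$$
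A path of $Y^v$ with control $w$ joins $x'$ to $x$. Since $Y^v_t\phi(x)=v(t)$, we get $\phi(x)-\phi(x')=\langle v,w\rangle+O(\|w\|^2_{L^1})$. The identities defining the orders hold for all times in $[-1,0]$ by analyticity, so $\|y(x')\|=O(\|w\|_{L^1})$. Thus
$$\|w\|_{L^2}^2\le C\|w\|_{L^1}^2\le C(\tau-\tau_0)\|w\|_{L^2}^2,$$
and $w$ vanishes on a larger interval. Hence $w=0$ on $[-1,0]$. ∎

## 3. Proof of Proposition 2

Suppose that $K$ is compact, has positive measure and contains no regular point.

The objects below depend on an index $k\to\infty$, which we usually omit. We extract subsequences freely. A limit statement proved along every sequence of choices is used as a uniform statement. Recall that $f_k$ *$\Gamma$-converges* to $f$ if $\liminf f_k(y_k)\ge f(y)$ whenever $y_k\to y$, with convergence for some such sequence. Every sequence has a $\Gamma$-convergent subsequence.

### 3.1. Blow-ups

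Start from $(X,su,K)$ with $0<s\le1$; the factor $s$ only slows down time. We allow analytic changes of coordinates, gauge changes and the scalings $(Y,u)\mapsto(sY,u/s^2)$. These operations preserve (2) and the notion of regular point.

**Definition 2.** A *blow-up* on an open set $O\subset\mathbb R^n$ is a sequence $(Y_k,u_k,K_k)$ obtained by these operations, such that:

1. $Y_k=Y(\cdot\,;\pi_k)$, where $\pi_k\to\pi_\infty$ in a finite-dimensional space and $Y(t,x;\pi)$ is analytic near $\{0\}\times O\times\{\pi_\infty\}$;
2. the limit system satisfies Hörmander's condition;
3. $u_k$ is locally uniformly bounded below and $\Gamma$-converges to some $f$;
4. $|O'\setminus K_k|\to0$ for every compact $O'\subset O$.

A *contact* is a pair $(y,\psi)$, with $\psi\in C^2$, such that $f-\psi$ has a finite local minimum at $y$. Its normal control, kernel and degree are computed in the limit system.

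Contacts exist. Sub-Riemannian balls are locally doubling [NSW85], so $K$ has a density point $x_0$. In privileged coordinates at $x_0$, take $Y=s\lambda_s^*X$ and the function $(u\circ\lambda_s-u(x_0))/s$, with $s\to0$. By the ball-box theorem this is a blow-up with locally bounded $f$, and some paraboloid touches $f$ from below.

**Let $Q$ be the least degree of a contact of any blow-up.**

Take a contact of degree $Q$. We may assume that $\psi$ is a quadratic polynomial. After the gauge change by $\psi$, we have a blow-up $(Y,u,K)$ near $0$ with $f\ge0=f(0)$, whose limit system has degree $Q$ at $(x,v)=(0,0)$. This blow-up is fixed from now on.

We use the exponential coordinates of a minimal basis $W_a$ of the limit system. We choose the elements of length one by going through the fields $\partial_t^jY^i_t|_{t=0}$ in order of increasing $j$. We use the following notation.

- $\hat Y$ is the part of weight $-1$ of the limit system.
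- $\xi\in\mathbb R^\kappa$ denotes the coordinates of weight one.
- $E(t)=\hat Y_t\xi$ is a $\kappa\times m$ matrix, and $\mathcal Y=\{E(\cdot)^Tp:p\in\mathbb R^\kappa\}$.
- $\mathcal P$ is the space of polynomials of weight $\le2$. Its subspace $\mathcal P_1$ consists of the affine functions of $\xi$, and $\mathcal P_2$ of the homogeneous polynomials of weight $2$.

By Hörmander's condition, $B\in\mathcal P_2$ is determined by its kernel $\hat Y_t\hat Y_{t'}B$. We identify the two.

### 3.2. Cells

A *cell* is a triple $(x,p,s)$, where $x$ is near $0$, $p$ is a small linear function of $\xi$, and $s>0$. Let $\Psi(y)=\exp(\sum y_aW_a)(x)$, with the brackets computed for $Y[p]$. Then $\Psi$ tends to the identity as $k\to\infty$ and $x,p\to0$.

The *chart* of the cell is $\Psi\circ\lambda_s$. In this chart we consider the system $sY[p]$, the function $\hat u=s^{-2}(u-p-\text{const})$ and the set $K$. The *defect* of the cell is the largest modulus, for $|t|\le\theta$, of the coefficients of the terms of weight $\le-2$ in this system. Here $\theta>0$ is small and is fixed in the next proof. The defect is nonincreasing in $s$.

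A sequence of cells is *dense* if $x,p,s\to0$, the defects are bounded, and condition 4 of Definition 2 holds on $\mathbb R^n$ in their charts.

**Lemma 1.** *Along a dense sequence, the rescaled systems satisfy conditions 1 and 2 on $\mathbb R^n$. They converge smoothly, for $|t|\le2\theta$, to a system of the form $\hat Y+(\text{terms of weight}\le-2)$.*

**Proof of Lemma 1.** Before dilation, $\Psi^*Y[p]$ is analytic in $(t,y)$ and in $\pi'=(\pi,x,p)$. Rescaling multiplies a term of weight $l$ by $s^{l+1}$. The terms of weight $\ge-1$ therefore form an analytic family in $(\pi',s)$, with limit $\hat Y$.

Finitely many coefficients $s^{-e}F(t,\pi')$ remain. Write $F=\sum F_j(\pi')t^j$. Rings of analytic germs are Noetherian, and their ideals are closed by Krull's theorem. Hence
$$F(t,\pi')=\sum_{j<N}F_j(\pi')\,G_j(t,\pi')$$
with $G_j$ analytic. We fix $\theta\le\frac12$ so that all these functions are analytic for $|t|\le3\theta$.

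The numbers $c_j=s^{-e}F_j(\pi')$, $j<N$, are bounded. Otherwise $F/\max_{j<N}|F_j|$ would converge to a nonzero analytic function vanishing on $[-\theta,\theta]$. Adding the $c_j$ to the parameters gives condition 1.

In the limit, $W_a$ has weight $\le-d_a$, and its part of weight $-d_a$ equals $\partial_a$ at the origin. So the matrix of the $W_a$ is unipotent at every point, which gives condition 2. ∎

A dense sequence is thus a blow-up on any open set where $\hat u$ is bounded below.

**Lemma 2.** *Let $(y,\psi)$ be a contact of a dense sequence, with normal control $v$. Its degree is $Q$, and:*

1. *$v\in\mathcal Y$;*
2. *every smooth function differs from a unique element of $\mathcal P$ by a function of order $\ge3$ at $(y,v)$, so all kernels along $v$ at $y$ belong to $\mathcal P_2$;*
3. *the kernel of $\psi$ satisfies $I-\mathbf B_{2\theta}\ge0$;*
4. *if $y=0$ and $v=0$, the limit system is $\hat Y$.*

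**Proof of Lemma 2.** The flow $P^v_t$ changes each $y_a$ by a polynomial of weight $<d_a$. So $Y^v$ also has the form given in Lemma 1, and its brackets $W_a$ form a basis at $y$. By the definition of $Q$, this basis is minimal.

In particular, $d\xi$ is an isomorphism on $V=\operatorname{span}\{Y^v_t(y)\}$. Thus $d\psi=p\cdot d\xi$ on $V$ for some $p$, and $v=E^Tp$. This proves (1). The normal control then exists for $|t|\le2\theta$.

The functions modulo those of order $\ge3$ form a space of dimension $\dim\mathcal P$. An element of $\mathcal P$ of order $\ge3$ is killed at $y$ by all words in the fields, so it is zero. This proves (2).

For (3), make the minimum strict by subtracting $|\cdot-y|^4$ from $\psi$. Then $\hat u-\psi$ has local minima tending to $y$, and we pass to the limit in the implication (2) of Section 1.

In case (4), the coordinates are the exponential coordinates of a minimal basis. They are privileged, so there is no term of weight $\le-2$. ∎

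### 3.3. An extremal kernel

Let $\mathcal R\subset\mathcal P_2$ be the closure of the set of kernels of contacts of dense sequences. The cells $(0,0,s)$, with $s\to0$ slowly, show that $0\in\mathcal R$.

For $B\in\mathcal P_2$, write $\hat Y_tB=b(t)\xi$. Given $\zeta\in\mathbb R^\kappa$, let $e$ solve the Jacobi equation
$$e(t)=b(t)\zeta+\int_0^t\big(B(t',t)^T-B(t,t')\big)e(t')\,dt'.\tag{3}$$
At a contact, this is the derivative of the equation $v(t)=Y^v_t\psi$ in the direction $\zeta\in V\cong\mathbb R^\kappa$. Set
$$J_B(t)=\det\Big(\zeta\mapsto\zeta+\int_0^tEe\Big),\qquad I(B)=\frac1\theta\int_{-\theta}^0J_B.$$

Let $\tau\le\theta$, $Gw=\int_{-\tau}^0Ew$, $S=I-\mathbf B_\tau$ and $\zeta_-=\zeta-Ge$. Then (3) reads $Se=b\zeta_-$.

Suppose that $I-\mathbf B_{2\theta}\ge0$. Then $S$ is positive and invertible. Indeed, a null vector extended by zero would be a null vector on $[-2\theta,0]$, hence an analytic solution of (3), hence zero. It follows that $J_B>0$ on $[-\theta,0]$.

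Adding $\frac12H\xi\cdot\xi$ to $B$ changes the equation to $Se=b\zeta_-+G^*H\zeta$. Therefore
$$J_{B+\frac12H\xi\cdot\xi}(-\tau)=J_B(-\tau)\det(I-GS^{-1}G^*H).\tag{4}$$
In particular, $J$ decreases when $H\geq0$ is added, as long as the second variation stays positive.

**Lemma 3.** *There is $C_1$ such that $J_B(-r)\ge1-C_1r\,I(B)$ for all $B\in\mathcal R$ and $0<r\le\theta$.*

**Proof of Lemma 3.** Let $B$ be the kernel of a contact $(y_0,\psi)$ at which the minimum is strict. Consider the semiconcave function
$$z\mapsto\min_y\{f(y)-\psi(y)+\tfrac12|y-z|^2\},$$
where $y$ ranges over a small closed ball. It has a strict minimum at $y_0$. By the theorems of Alexandrov and Jensen [CIL92, Appendix], it is twice differentiable, with Hessian $0\le A\le I$, at points $z$ arbitrarily close to $y_0$.

Let $y$ be the minimizer for such a $z$. The function $\psi_1=\psi+(z-y)\cdot(\,\cdot-y)$ has at $y$ a kernel $B_1$ close to $B$. For $\epsilon>0$ and $A_\epsilon=A-\epsilon I$, adding to $\psi_1$ the quadratic form with Hessian $A_\epsilon(I-A_\epsilon)^{-1}$ gives a contact at $y$. By Lemma 2(3), these Hessians stay bounded on $V$ as $\epsilon\to0$. Hence $V\subset\operatorname{Im}(I-A)$, and the kernels converge to
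$$B'=B_1+\tfrac12H\xi\cdot\xi\in\mathcal R,\qquad H\ge0.$$

When $z$ moves by $\dot z$ among points of differentiability, the contact point moves by $\dot y=(I-A)\dot z$ and its covector by $D^2\psi\,\dot y+A\dot z$, to first order. So every solution of (3) for $B'$ is a derivative of normal controls of contacts. By Lemma 2(1), it belongs to $\mathcal Y$.

Consequently $J_{B'}$ lies in a fixed finite-dimensional space of smooth functions, namely the polynomials of degree $\le\kappa$ in the entries of $\int_0^tEE^T$. All norms on this space are equivalent, $J_{B'}\ge0$ and $J_{B'}(0)=1$. Thus $J_{B'}(-r)\ge1-C_1rI(B')$. By (4), $J_{B_1}\ge J_{B'}$, so the inequality holds for $B_1$. Let $z\to y_0$. ∎

Let $|B|_r$ be the Hilbert–Schmidt norm of $\mathbf B_r$, and set
$$\Phi(B)=J_B(-r)+2C_1r\,I(B)+|B|_r^2.$$
On $\mathcal R$ we have $\Phi\ge1+C_1rI+|B|_r^2$, while $\Phi(0)=1+2C_1r$. So $\Phi$ attains its minimum on $\mathcal R$ at some $B_0$, and
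$$|B_0|_r^2\le2C_1r,\qquad J_{B_0}(-r)\ge1-2C_1r.$$
Put $\ell=-d\Phi(B_0)$. For $H\ge0$ and $N=G^*HG$ on $L^2[-r,0]$, formula (4) gives
$$\ell(\tfrac12H\xi\cdot\xi)\ge\Big(\frac{J_{B_0}(-r)}{1+|B_0|_r}-2|B_0|_r\Big)\operatorname{tr}N.$$
We fix $r$ so small that the right-hand side is positive for all $H\ge0$, $H\neq0$.

For a system as in Lemma 1, the Hamilton–Jacobi equation preserves $\mathcal P$. It is a Riccati equation on the part of weight two, and it is then linear on the rest. So the gauge change by $B_0$ is defined on all of $\mathbb R^n$, on a fixed short interval $[-\theta_1,0]$.

The fields of $\hat Y[B_0]$ are homogeneous of weight $-1$ and satisfy Hörmander's condition. Choose a basis $\hat D_a=\hat Y[B_0]^{i_a}_{t_a}$ of their span, with $t_a\in[-\theta_1,0]$. The map $\phi\mapsto(\hat D_a\hat D_b\phi)$ is injective on $\mathcal P_2$. Hence there are constants $c_{ab}$ such that
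$$L=\sum c_{ab}\hat D_a\hat D_b\quad\text{satisfies}\quad L\phi=\ell(\phi)\text{ on }\mathcal P_2.$$

The form $(c_{ab})$ is positive definite on the subspace of vectors $(\hat D_ap)_a$, $p\in\mathcal P_1$. If $\mu$ is orthogonal to this subspace, then $(\sum\mu_a\hat D_a)^2$ vanishes on $\mathcal P_2$. By adding large multiples of such squares, we make the symmetric part of $(c_{ab})$ positive definite. Then Lemma A of the appendix applies to $L$.

For a general limit system from Lemma 1, we define $L$ by the same formula, using its own gauge change by $B_0$. This operator has the same values on $\mathcal P$.

### 3.4. Linearization

We now label cells by $(x,q,s)$ with $q\in\mathcal P_1$. The function $p=p(x,q)$ is determined by requiring that $(B_0+q-p)\circ\Psi$ have no Taylor term of weight one.

Near $0$, this condition defines a smooth bijection between $p$ and the slope $\nabla q$. To see this, let $W_a$ be of length one, of order $j_a$ in $t$. By the choice of the basis, $\hat Y_t\xi_a=O(t^{j_a})$. At the limit parameters, the derivative of $Y[p]_tB_0(0)$ in the direction $p=\xi_a$ is
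$$\int_0^t(Y_{t'}\xi_a)\cdot[Y_{t'},Y_t]B_0(0)\,dt'=O(t^{j_a+1}).$$
So the derivative of the condition with respect to $p$ is $-I$ plus a strictly triangular matrix, and the implicit function theorem applies.

In the chart of the cell, set $\hat g=s^{-2}(u-B_0-q)$. For a suitable choice of the constant in $\hat u$, we have $\hat u=\hat g+\hat\phi$, where $\hat\phi\to B_0$ smoothly.

**Lemma 4.** *Let $\mathcal C_k$ be sets of cells such that every sequence taken from them is dense. If $\delta_k\to0$ slowly enough, the following holds along every such sequence. If $\hat g/\delta$ is locally bounded below and $\Gamma$-converges to $h$, then $Lh\le0$ in the viscosity sense.*

**Proof of Lemma 4.** Fix $N$. Consider all cells of $\mathcal C_k$, all points $|y|\le N$, and all $\psi$ with $C^3$-norm at most $N$ on the unit ball around $y$, such that $\hat u-\psi$ attains its minimum over that ball at $y$. By compactness and the definition of $\mathcal R$, the kernel of $\psi$ is within some $\epsilon_k(N)\to0$ of $\mathcal R$.

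The kernel of $\hat\phi$ along the same control is the kernel of $B_0+q-p$ for $Y[p]$, at a point and along a control that tend to $0$. After enlarging $\epsilon_k(N)$, it is within $\epsilon_k(N)$ of $B_0$. We require $\epsilon_k(N)=o(\delta_k)$ for every $N$.

Let a smooth $\psi$ touch $h$ from below at $y$. We may assume that the minimum is strict on a ball of radius $2$. Then $\hat\phi+\delta\psi$ touches $\hat u$ from below, up to a constant, at points tending to $y$. In particular $(y,B_0)$ is a contact.

Let $\psi'\in\mathcal P$ be associated with $\psi$ by Lemma 2(2), and let $\psi''$ be its part of weight two. The kernel of $\hat\phi+\delta\psi$ is $B_0+\delta\psi''+o(\delta)$, and it is within $o(\delta)$ of $\mathcal R$. Since $B_0$ minimizes $\Phi$, we get $\ell(\psi'')\le0$. Orders are gauge invariant, so $L\psi(y)=L\psi'=\ell(\psi'')\le 0$. ∎

**Lemma 5.** *Suppose that, along a dense sequence, $\hat g$ $\Gamma$-converges to a nonnegative function that vanishes somewhere. Then this function is identically zero and the defects tend to $0$. Such a sequence exists.*

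**Proof of Lemma 5.** If $\delta\to0$ slowly, $\hat g/\delta$ converges to the function $h$ equal to $0$ on the closed zero set and to $+\infty$ elsewhere. By Lemmas 4 and A, $h$ is finite almost everywhere. So the zero set is $\mathbb R^n$. Then $(0,B_0)$ is a contact. Its normal control $v$ belongs to $\mathcal Y$ and satisfies $W_a^vB_0(0)=p_a$ for $d_a=1$, where $v=E^Tp$. The triangularity noted above forces $p=0$, because $W_aB_0(0)=0$ for these $a$. Lemma 2(4) now shows that the defects tend to $0$.

For existence, let $(y,\psi)$ be a contact of a dense sequence $(x,p,s)$, with kernel $B$ and normal control $E^T\bar p$. Consider the cells centered at the point with coordinates $y$, with linear function $p+s\bar p\cdot\xi$ and radius $\epsilon s$. For fixed $\epsilon$, their charts converge to dilated privileged coordinates at the contact, so their defects tend to $0$.

Up to a constant, the Taylor polynomial of degree two of $\psi-\bar p\cdot\xi$ has order $\ge2$ and kernel $B$. Its rescalings therefore converge to $B$ as $\epsilon\to0$. Letting $\epsilon\to0$ slowly gives a dense sequence whose limit $f$ satisfies $f\ge B$ and $f(0)=0$. A diagonal argument gives the same for $B_0\in\mathcal R$. ∎

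We will often use the following comparison of charts.

**(C)** Suppose that $(x,q,s)$ has bounded defect, $x'$ stays bounded in its chart, $\nabla q'-\nabla q=O(s)$, and $s'\asymp s$. Then $p'-p=O(s)$. In the first chart, $Y[p']$ converges to a system of the form given in Lemma 1. So the transition map to the chart of $(x',q',s')$ converges smoothly to a polynomial diffeomorphism, and the new defects are bounded. If $\nabla q'-\nabla q=o(s)$, the gauge changes by $B_0+q$ and by $B_0+q'$ have the same limit.

### 3.5. A stopping time

Fix a sequence $(x^0,q^0,s^0)$ given by Lemma 5. Let $\Omega_l$ be the Euclidean ball of radius $l$ in its chart, and write $|\Omega|=(s^0)^Q$. From now on, $Y$ denotes $Y[B_0+q^0]$ on $[-\theta_1,0]$, $g=u-B_0-q^0$, and $q$ stands for $q-q^0$. The *box* $U(x,q,s)$ is the set $\{\|y\|<1\}$ in the chart of the cell. Its measure is comparable to $s^Q$.

By (C) and Lemma 5, we can choose $R\to\infty$ and $s_0/s^0\to0$ so slowly that $Rs_0=o(s^0)$ and:

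- $|\Omega_6\setminus K|=o(s_0^QR^{-Q-1})$;
- $g\ge-o(s_0^2)$ on $\Omega_6$;
- along any sequence $(x,0,s_0)$ with $x\in\overline\Omega_5$, the defect tends to $0$ and $\hat g$ $\Gamma$-converges to $0$.

Next choose $\delta\to0$ so slowly that the last two statements also hold for $g/\delta$. We also require Lemma 4 to apply to all cells with $x\in\overline\Omega_5$, $s\le s_0$ and $|\nabla q|\le s_0$ that satisfy (G2) below.

**Definition 3.** A cell $(x,q,s)$, with $x\in\overline\Omega_5$ and $s\le s_0$, is *good* if:

- **(G1)** $|q(x)|+s_0|\nabla q|\le\delta s_0^2$;
- **(G2)** its defect is at most $1$, and $|U(x,q,Rs')\setminus K|\le s'^Q/R$ for $s\le s'\le s_0$;
- **(G3)** $g-q\ge-\delta s'^2$ on $U(x,q,s')$ for $s\le s'\le Rs_0$, and $g-q\le\delta s^2$ at some point of $U(x,q,s)$.

A good cell stays good when $s$ increases up to $s_0$. For each $\epsilon>0$, all cells $(x,0,\epsilon s_0)$ are good for large $k$.

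**Lemma 6.**

1. *Along any sequence of good cells, the defects tend to $0$, the rescaled systems $Y[q]$ converge to $\hat Y[B_0]$, and $\hat g/\delta$ $\Gamma$-converges to a supersolution $h\not\equiv+\infty$ with $h\ge-(1+\|y\|)^2$.*
2. *If two good cells $(x,q,s)$ and $(x',q',s)$ have intersecting boxes, then $|q-q'|(x)+s|\nabla q-\nabla q'|\le C\delta s^2$.*
3. *For each large $k$, the radii of the good cells are bounded away from $0$.*

**Proof of Lemma 6.** Part (1) follows from Lemmas 4 and 5.

For (2), define $s'$ by $|q-q'|(x)+s'|\nabla q-\nabla q'|=\delta s'^2$. By (G1), $s'\le Cs_0$. Suppose that $s'/s\to\infty$, and rescale both cells at radius $\min(s',s_0)$. The transition map tends to the identity, and $q'-q$, normalized like $\hat g/\delta$, tends to a nonzero $\bar q\in\mathcal P_1$. By (G3), both $h$ and $h-\bar q$ are $\ge-\|y\|^2$ and vanish at $0$. This contradicts Lemma A(3).

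For (3), fix $k$ and suppose that there are good cells with $s\to0$ and $(x,q)$ convergent. At the limit, the defect is bounded at all radii. So the terms of weight $\le-2$ vanish, and $y_a$ has order $\ge d_a$. By (G3), the continuity of $u$ and the definition of $p(x,q)$, the limit point is regular. By (G2) it belongs to the closed set $K$, which is impossible. ∎

For $y\in\Omega_5$, set
$$\rho(y)=\inf\{s:\ y\in U(x,q,s)\text{ for a good cell }(x,q,s)\}.$$
Then $0<\rho=o(s_0)$. Choose measurably such a cell with $s\le2\rho(y)$, call its affine function $q_y$, and write $U(y,s)=U(y,q_y,s)$. Comparing with the good cells $(y,0,\epsilon s_0)$ gives
$$|q_y(y)|+s_0|\nabla q_y|=o(\delta s_0^2).\tag{5}$$

**Our aim is to find a good cell centered at some $y$ with radius $\rho(y)/2$.** This will be a contradiction.

Call $(y,s)$ *admissible* if $\vartheta\rho(y)\le s\le s_0/\vartheta$. For fixed $\vartheta$, the cell $(y,q_y,s)$ is comparable with a good cell in the sense of (C). By Lemma 5, its defect tends to $0$ and $Y[q_y]$ converges to $\hat Y[B_0]$.

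Let $y'\in U(y,Ns)$ and $\bar s=\max(s,\rho(y))$. By (C), $\rho(y')\le C_N\bar s$. Lemma 6(2) then gives
$$q_{y'}-q_y=O(\delta\bar s^2)\quad\text{on }U(y,\bar s).\tag{6}$$
Using (C) again, we obtain
$$U(y',s)\subset U(y,C_Ns),\qquad U(y,s)\subset U(y',C_Ns),\qquad\rho(y)\le C_N\max(s,\rho(y')).\tag{7}$$
We now let $\vartheta\to0$ so slowly that these statements persist and $\delta\vartheta^{-N}\to0$ for every $N$. By (7), the usual Vitali and Whitney covering arguments apply to admissible boxes. In particular, their maximal function is of weak type $(1,1)$.

### 3.6. A smooth approximation

Take a finite Whitney cover of $\Omega_4$ by boxes $U_i=U(y_i,s_i)$, where $s_i$ is a small fixed multiple of $\rho(y_i)$. The enlarged boxes $U(y_i,3s_i)$ have bounded overlap. When two of them meet, we call them neighbours; their radii are then comparable. Let $\chi_i$ be a partition of unity subordinate to the $U_i$, uniformly smooth in their charts. Write $q_i=q_{y_i}$.

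By Lemma 6(1) and the metrizability of $\Gamma$-convergence, we can choose supersolutions $h_i$ of $L$, with a uniform quadratic lower bound, that have the same limits as $(g-q_i)/\delta s_i^2$ along every sequence of boxes. Let $h_i^\circ$ be a solution of $Lh=0$ on $\{\|y\|<2\}$ that is nearest to $h_i$ in $L^1$. By Lemma A and hypoellipticity, the $h_i^\circ$ are uniformly smooth on the unit box. Define
$$\tilde g=\sum_i\chi_i\,(q_i+\delta s_i^2h_i^\circ).$$
By (6), $\tilde h_i=(\tilde g-q_i)/\delta s_i^2$ is uniformly smooth in the chart of $U_i$.

Let $w(t,x)$ be the normal control of $\tilde g$ at $x$. Set
$$T_t(x)=P_t^{w(\cdot,x)}(x),\qquad J_t=\det dT_t,\qquad D_t=T_t^*Y_t.$$
An index $a$ denotes the component $i_a$ at time $t_a$.

In the chart of $U_i$, after the gauge change by $q_i$, the function $\tilde g$ is $O(\delta)$ in every $C^N$ norm. With (5), this shows that $T_t$ is a local diffeomorphism and that
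$$J_t=1+o(1),\quad w=o(\delta s_0),\quad D_tw=O(\delta),\quad D_a^2w=O(\delta/\rho),\tag{8}$$
$$D_aw_b=\delta\,\hat D_a\hat D_b\tilde h_i+o(\delta)\quad\text{on }U_i.$$
In the chart of any admissible box, $sD_t$ converges locally uniformly to $\hat Y[B_0]_t$. Indeed, this holds for $sY[q_i]$ by (C) and (6), and a field that is $o(1)$ in a chart of radius $s_i$ remains so at larger radii.

The derivatives of $D_t$ are not controlled in large boxes. But $D_t$ is the pull-back of a smooth field, so
$$\operatorname{div}(J_aD_a)=J_a\,(\operatorname{div}Y_a)\circ T_{t_a}=O(1).\tag{9}$$
Consequently the flow of $D_a$ distorts volume by a factor $1+o(1)$ over times $O(s_0)$. Define
$$F=\sum c_{ab}\operatorname{div}(w_bJ_aD_a).$$
On $U_i$ we have $F=\delta L\tilde h_i+o(\delta)$.

**Lemma 7.** *The boxes $U_i$ meeting $\Omega_3$ split into two families. The first has total measure $o(|\Omega|)$. Along every sequence from the second, whose members we call quiet, $\tilde h_i$ and $h_i$ converge on the unit box to the same solution of $Lh=0$. In particular $\int_{\Omega_3}F^2=o(\delta^2|\Omega|)$.*

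**Proof of Lemma 7.** Let $\chi\ge0$ be a fixed cutoff in the chart of $\Omega$, supported in $\Omega_4$ and equal to $1$ near $\overline\Omega_3$. Since $F$ is a divergence, (8) gives $\int\chi F=o(\delta|\Omega|)$. With $\nu_i=-Lh_i\ge0$, we get
$$\sum_i\chi(y_i)\,s_i^Q\Big(-\int\chi_i\,d\nu_i+\int(\tilde h_i-h_i)L^*\chi_i\Big)=o(|\Omega|).$$

Split the last integrals using the partition $(\chi_l)$, and read the terms with a given $l$ in the chart of $U_l$. By (C), the operators $L$ of neighbouring boxes agree there up to $o(1)$, after scaling. By Lemma A(2), so do the differences $\tilde h_i-h_i$, in $L^1$. Since $\sum_iL^*\chi_i=L^*1=0$, these terms add up to $o(s_l^Q)$. Hence
$$\sum_i\chi(y_i)s_i^Q\int\chi_i\,d\nu_i=o(|\Omega|).$$

By bounded overlap, outside a family of total measure $o(|\Omega|)$, the mass of $\nu_l$ on $\{\|y\|<2\}$ is $o(1)$ for all neighbours $l$ of $i$. For these $l$, $h_l^\circ-h_l\to0$ in $L^1$, which gives the claim. Finally, $F=o(\delta)$ on quiet boxes and $F=O(\delta)$ everywhere. ∎

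### 3.7. A square function estimate

**Lemma 8.** *For all $a,b$, we have $\int_{\Omega_1}|D_aw_b|^2=o(\delta^2|\Omega|)$.*

**Proof of Lemma 8.** Call $\phi\in\mathcal P$ *small* if its nonconstant coefficients are $O(\delta)$. For such $\phi$, define $w^\phi,T^\phi,D^\phi,F^\phi$ as above, with $\phi$ in place of $\tilde g$. Put $G=\tilde g-\phi$ and $|DG|=\sup_t|D_tG|$.

*Step 1: linearization.* We have $w=Y^w\tilde g$ and $w^\phi=Y^{w^\phi}\phi$. Differentiating the definition of $T_t$ gives
$$Y^w_t=D_t+\int_0^t(D_tw(t'))\cdot Y^w_{t'}\,dt'.$$
With (8), these identities yield
$$w(t)-w^\phi(t)=D_tG+O(\delta|DG|).\tag{10}$$

Now work in the chart of an admissible box, with $G$ divided by $s^2$ and $D$ multiplied by $s$. Assume that $DG=O(\delta)$ locally in these units. For a test function $\chi$, we claim that
$$\int\chi\,D_bG=-\int G\,\hat D_b\chi+o(1)\big(\|G\|+\|DG\|\big),\tag{11}$$
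$$\int\chi F=\text{const}\int\chi-\sum c_{ab}\int\hat D_a\chi\;D_bG+o(1)\|DG\|+O(\delta s).\tag{12}$$
The norms are $L^1$ norms near the support of $\chi$.

Formula (11) is an integration by parts with $J_bD_b$, using (8) and (9). It holds for any smooth $G$.

For (12), let $F_{ab}=\operatorname{div}(w_bJ_aD_a)$ and $\Theta=(T^\phi_{t_a})^{-1}T_{t_a}$. By (10), $\Theta$ moves points by $O(|DG|)$ in the chart, so it has degree one. It carries $D_a$ to $D_a^\phi$ and $J_a\,dx$ to $J^\phi_a\,dx$. Hence
$$\int(\chi\circ\Theta)F_{ab}-\int\chi F^\phi_{ab}=-\int\big(w_b-w_b^\phi\circ\Theta\big)J_a\,(D_a^\phi\chi)\circ\Theta.$$
Here $F_{ab}=O(\delta)$, the function $F^\phi_{ab}$ is constant up to $O(\delta s)$, and $w_b-w^\phi_b\circ\Theta=D_bG+O(\delta|DG|)$. This gives (12).

*Step 2: a local inequality.* In this step, $s_j=2^{-j}s_0$. For admissible $(y,s_j)$, let
$$\beta_j(y)^2=\min_{\phi\in\mathcal P}\ \frac1{|U(y,s_j)|}\int_{U(y,s_j)}\Big(s_j^{-4}|G|^2+s_j^{-2}|DG|^2\Big),$$
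and set $\beta_j(y)=0$ otherwise.

Since $\Psi$ tends to the identity, the space $\mathcal P$ read in rescaled charts converges to $\mathcal P$. By (6) and Taylor's formula, $\beta_j\le C\delta\min(1,s_j/\rho)$, and the minimizing $\phi$ is small. By (5), $\beta_j=o(\delta)$ for fixed $j$.

Fix a dense sequence $(\psi_l)$ in the space of test functions of integral zero. Let $\gamma_j(y)^2=\sum_{l\le N}|\int\psi_lF|^2$, computed in the chart of $U(y,s_j)$.

We claim that for each $\eta>0$ there is $N$ with the following property. For large $k$, $y\in\Omega_2$, $j\ge0$ and $s_j\ge4^N\vartheta\rho(y)$,
$$\beta_j(y)^2\le\eta\sum_{l=1}^N2^{-l/2}\Big(\beta_{j-l}(y)^2+s_j^{-Q}\int_{U(y,2s_j)}\beta_{j+l}^2\Big)+N\big(\gamma_j(y)^2+\delta^2s_j^2\big).\tag{13}$$

Suppose not, and take counterexamples with $N,k\to\infty$. In their charts, let $\phi$ be the minimizer and let $\beta=\beta_j(y)$.

The bounds $\beta_{j-l}\le C2^{l/4}\beta$ and a telescoping sum show that $G/\beta$ and $DG/\beta$ are bounded in $L^2_{loc}$. They also show that the mean square of the weak limit $h$ of $G/\beta$ on $\{\|y\|<\Lambda\}$ is $O(\Lambda^{9/2})$. By (11) and (12), $Lh$ is constant. So $h\in\mathcal P$ by Lemma A(4).

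For each large fixed $l$, cover the unit box with bounded overlap by boxes of radius $s_{j+l}$. Choose their centers so that $\beta_{j+l}^2$ is at most its local average there. On these boxes, $(G,DG)/\beta$ is approximated by elements of a precompact finite-dimensional family, with total squared error $O(4^{-l}2^{l/2})$. Hence $(G,DG)/\beta$ converges strongly on the unit box.

Adding to $\phi$ the polynomial corresponding to $\beta h$ now gives $\beta=o(\beta)$. This contradiction proves (13).

*Step 3: summation.* The kernels defining $\gamma_j$ have integral zero and size $O(s_j^{-Q})$, and they are supported in $U(y,Cs_j)$. On a box of radius $s_{j'}<s_j$, they oscillate by $O(2^{j-j'}s_j^{-Q})$. Schur's test applied to their scalar products gives
$$\sum_j\int_{\Omega_2}\gamma_j^2\le C_N\int_{\Omega_3}F^2=o(\delta^2|\Omega|).$$

Integrate (13) over $\Omega_2$ and sum over $j\geq0$. The sum is finite by Lemma 6(3). Three kinds of terms are left over.

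- The scales $s_j<4^N\vartheta\rho$ contribute $O_N(\vartheta^2\delta^2|\Omega|)$.
- The indices $-N\le j<0$ contribute $o(\delta^2|\Omega|)$.
- The boundary layers of $\Omega_2$, of relative measure $O(s_j/s^0)$, contribute $o(\delta^2|\Omega|)$.

By (7), the remaining terms multiplied by $\eta$ are at most $C\eta$ times the left-hand side, with $C$ independent of $N$. For small $\eta$ we conclude that
$$\sum_{j\ge0}\int_{\Omega_2}\beta_j^2=o(\delta^2|\Omega|).\tag{14}$$

*Step 4: integration along orbits.* Let $\Delta_\sigma^2$ be the symmetric second difference of step $\sigma$ along the flow of $D_a$. The map $T_{t_a}$ sends this flow to the flow of $Y_a$. Hence $\Delta^2_\sigma(w_b^\phi\circ\Theta)=O(\delta\sigma^2)$ for small $\phi$.

Take $s_j$ comparable to $\sigma$ and large enough that $U(y,s_j)$ contains the relevant orbits. By (9) and (10), for admissible $(y,\sigma)$, the mean of $|\Delta^2_\sigma w_b|^2$ on $U(y,\sigma)$ is at most $C\sigma^2\beta_j(y)^2+C\delta^2\sigma^4$. Where $\sigma\le C\vartheta\rho$, we use instead $|\Delta_\sigma^2w_b|\le C\delta\sigma^2/\rho$, from (8). With (14), this gives
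$$\int_0^{s_0}\int_{\Omega_{3/2}}|\Delta^2_\sigma w_b|^2\,dx\,\frac{d\sigma}{\sigma^3}=o(\delta^2|\Omega|).$$

For a smooth function $\varphi$ on $[-3,3]$, the characterization of $H^1$ by second differences gives
$$\int_{-1}^1|\varphi'|^2\le C\sup|\varphi|^2+C\int_0^1\int_{-2}^2|\Delta_\sigma^2\varphi|^2\,dt\,\frac{d\sigma}{\sigma^3}.$$
Apply this at scale $s_0$ to $w_b$ along each orbit, and integrate over the starting points. The flow almost preserves volume and $w=o(\delta s_0)$, so the lemma follows. ∎

### 3.8. Conclusion

By Lemmas 7 and 8 and the maximal inequality, there are points $y\in\Omega_{1/2}$ with the following properties, uniformly over the admissible boxes $U(y,s)$:

- the mean of $\delta^{-2}\sum|D_aw_b|^2$ is $o(1)$;
- the proportion covered by boxes that are not quiet is $o(1)$;
- the proportion lying outside $K$ is $o(R^{-Q-1})$.

*Claim. For any sequence $s\in[\rho(y),s_0]$, the $\Gamma$-limit $h$ of $(g-q_y)/\delta s^2$ in the chart of $U(y,s)$ belongs to $\mathcal P_1$.*

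By (6), the functions $(\tilde g-q_y)/\delta s^2$ converge locally uniformly to some $\tilde h$. By (10) and (11), $(w_b-w_b^{q_y})/\delta s$ converges weakly to $\hat D_b\tilde h$. Its derivative along $sD_a$ tends to $0$ in $L^2_{loc}$, by the choice of $y$ and by (5). So (11) gives $\hat D_a\hat D_b\tilde h=0$ for all $a,b$. By Hörmander's condition, each $\hat D_b\tilde h$ is constant, and hence $\tilde h\in\mathcal P_1$.

It remains to see that $h=\tilde h$. Near a point where $\rho/s$ stays bounded below, the Whitney boxes are quiet, and Lemma 7 gives the equality. At a point where $\rho/s\to0$, we use (G3) and (6): we have $g-\tilde g\ge-C\delta\rho^2$, and $g-\tilde g\le C\delta\rho^2$ somewhere in the box of radius $C\rho$. This proves the claim.

Apply the claim with $s=\rho(y)$. It gives $q\in\mathcal P_1$, with $q-q_y=O(\delta\rho(y)^2)$ on $U(y,\rho(y))$, such that $(g-q)/\delta\rho(y)^2$ $\Gamma$-converges to $0$. We check that the cell $(y,q,\rho(y)/2)$ is good for large $k$.

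Condition (G1) follows from (5). The defect tends to $0$ by (C) and Lemma 5. The density bound in (G2) follows from the choice of $y$ when $Rs'\le s_0$, and from the bound on $|\Omega_6\setminus K|$ otherwise. The second part of (G3) follows from the $\Gamma$-convergence to $0$.

The first part of (G3) holds for $s'\ge s_0$, by (5) and the bound $g\ge-o(\delta s_0^2)$. Suppose that it fails at radii $s'\in[\rho(y)/2,s_0]$. By the claim, the limit $h$ of $(g-q)/\delta s'^2$ is affine, and it is $\le-1$ somewhere. If $s'/\rho(y)$ stays bounded, then $h=0$ by the choice of $q$. If $s'/\rho(y)\to\infty$, then (G3) for the good cell defining $q_y$ gives $h\ge-C\|\cdot\|^2$ and $h(0)=0$, so again $h=0$. Both cases are impossible.

The cell is therefore good, which contradicts the definition of $\rho(y)$. This proves Proposition 2. ∎

## 4. End of the proof of Theorem 1

Let $u$ be as in Section 1. Consider the set of points having two calibrated geodesics, or one that is not normal. It is a projection of a Borel set of pairs of paths, so it is Lebesgue measurable. It contains no regular point by Proposition 1, and its compact subsets are null by Proposition 2. Hence it is null.

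Let $\alpha$ be an optimal plan. Its support $\Gamma$ is $c$-cyclically monotone. Write $\Gamma$ as an increasing union of compact sets $\Gamma_l$. By the Rockafellar–Rüschendorf construction [Vi08, Chapter 5], for each $l$ there is a function $u$ as in Section 1 whose minimum at $x$ is attained at $z$ whenever $(x,z)\in\Gamma_l$. All minimizing geodesics from such a $z$ to $x$ are calibrated.

So, for Lebesgue-almost every $x$, there is at most one $z$ with $(x,z)\in\Gamma$. That point is joined to $x$ by a unique minimizing geodesic, which is normal. Since $\mu$ is absolutely continuous, $\alpha$ is induced by a map.

If $\alpha'$ is another optimal plan, then $(\alpha+\alpha')/2$ is optimal, so it is also induced by a map. Hence $\alpha=\alpha'$. ∎

## Appendix A. Supersolutions

**Lemma A.** *Let $L=\sum c_{ab}D_aD_b$ on $\mathbb R^n$, where $(c_{ab})$ has positive definite symmetric part. Assume that the $D_a$ are polynomial fields with terms of weight $\le-1$, whose parts of weight $-1$ satisfy Hörmander's condition. Let $\mathcal H_C$ be the set of lower semicontinuous functions $h\not\equiv+\infty$ with $h\ge-C(1+\|y\|)^2$ and $Lh\le0$ in the viscosity sense.*

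1. *Each $h\in\mathcal H_C$ is locally integrable, $-Lh$ is a nonnegative measure, and $h$ is smooth on any open set where this measure vanishes.*
2. *In $\mathcal H_C$, $\Gamma$-convergence implies convergence in $L^1_{loc}$.*

*If the $D_a$ are homogeneous, then moreover:*

3. *no $h\in\mathcal H_C$ satisfies $h(0)=0$ and $h\ge\max(0,p\cdot\xi)-C'\|y\|^2$ with $p\ne0$;*
4. *if $Lh$ is constant and the mean square of $h$ on $\{\|y\|<\Lambda\}$ is $o(\Lambda^6)$, then $h\in\mathcal P$.*

**Proof of Lemma A.** The operator $L$ is a sum of squares of bracket-generating fields plus a drift, and $L^*1=0$. Its diffusion semigroup $P_t$ has a smooth positive kernel [Hö67, Bo69]. For a large $N$ divisible by all the $d_a$, the polynomial $V=1+\sum y_a^{2N/d_a}$ satisfies $LV\le C_NV$. So the kernel has moments of all orders.

Let $\varphi\le h$ be smooth with polynomial growth. At a negative minimum of $h-P_t\varphi+\epsilon e^{(C_N+1)t}V$ over a bounded time interval, the viscosity inequality would fail. Hence $P_t\varphi\le h$. By monotone approximation,
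$$P_th\le h.$$

(1) This inequality gives local integrability and $Lh=\lim_{t\to0}(P_th-h)/t\le0$ in the sense of distributions. Where $Lh=0$, hypoellipticity shows that $h$ agrees almost everywhere with a smooth function. Lower semicontinuity and $P_th\le h$ give equality everywhere.

(2) Let $h_k$ $\Gamma$-converge to $h$. Applying $P_th_k\le h_k$ along recovery sequences shows that $h_k$ is bounded in $L^1_{loc}$, and that any weak limit $\sigma$ satisfies $P_t\sigma\le h$. So $\sigma\le h$. On the other hand, $(h-h_k)_+\to0$ in $L^1_{loc}$ by dominated convergence. Together these facts give $h_k\to h$ in $L^1_{loc}$.

(3) By homogeneity, $P_th(0)\ge c\sqrt t-Ct$. This is positive for small $t$, which contradicts $P_th(0)\le h(0)$.

(4) Subtract a multiple of $\xi_1^2$ so that $Lh=0$. Apply the interior hypoelliptic estimates to $h\circ\lambda_\Lambda$ and let $\Lambda\to\infty$. Every derivative $\partial^\alpha h$ with $\sum\alpha_ad_a\ge3$ vanishes. ∎

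## References

[AL09] A. Agrachev, P. Lee, Optimal transportation under nonholonomic constraints, *Trans. Amer. Math. Soc.* 361 (2009).

[AR04] L. Ambrosio, S. Rigot, Optimal mass transportation in the Heisenberg group, *J. Funct. Anal.* 208 (2004).

[Ba19] Z. Badreddine, Mass transportation on sub-Riemannian structures of rank two in dimension four, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 36 (2019).

[BR20] Z. Badreddine, L. Rifford, Measure contraction properties for two-step analytic sub-Riemannian structures and Lipschitz Carnot groups, *Ann. Inst. Fourier* 70 (2020).

[BR19] D. Barilari, L. Rizzi, Sub-Riemannian interpolation inequalities, *Invent. Math.* 215 (2019).

[Be96] A. Bellaïche, The tangent space in sub-Riemannian geometry, in *Sub-Riemannian Geometry*, Birkhäuser, 1996.

[Bo69] J.-M. Bony, Principe du maximum, inégalité de Harnack et unicité du problème de Cauchy pour les opérateurs elliptiques dégénérés, *Ann. Inst. Fourier* 19 (1969).

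[Br91] Y. Brenier, Polar factorization and monotone rearrangement of vector-valued functions, *Comm. Pure Appl. Math.* 44 (1991).

[Ca89] L. Caffarelli, Interior a priori estimates for solutions of fully non-linear equations, *Ann. of Math.* 130 (1989).

[CH15] F. Cavalletti, M. Huesmann, Existence and uniqueness of optimal transport maps, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 32 (2015).

[C+25] Y. Chitour, F. Jean, R. Monti, L. Rifford, L. Sacchelli, M. Sigalotti, A. Socionovo, Not all sub-Riemannian minimizing geodesics are smooth, arXiv:2501.18920.

[CLY22] V. Chousionis, S. Li, R. Young, The strong geometric lemma for intrinsic Lipschitz graphs in Heisenberg groups, *J. Reine Angew. Math.* 784 (2022).

[CIL92] M. Crandall, H. Ishii, P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, *Bull. Amer. Math. Soc.* 27 (1992).

[Do85] J. Dorronsoro, A characterization of potential spaces, *Proc. Amer. Math. Soc.* 95 (1985).

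[FR10] A. Figalli, L. Rifford, Mass transportation on sub-Riemannian manifolds, *Geom. Funct. Anal.* 20 (2010).

[FY97] J.-P. Françoise, Y. Yomdin, Bernstein inequalities and applications to analytic geometry and differential equations, *J. Funct. Anal.* 146 (1997).

[HZ26] B.-X. Han, Z.-N. Zhu, Stability of optimal transport on sub-Riemannian manifolds, arXiv:2610.09688.

[Hö67] L. Hörmander, Hypoelliptic second order differential equations, *Acta Math.* 119 (1967).

[Je14] F. Jean, *Control of Nonholonomic Systems: from Sub-Riemannian Geometry to Motion Planning*, Springer, 2014.

[Mc01] R. McCann, Polar factorization of maps on Riemannian manifolds, *Geom. Funct. Anal.* 11 (2001).

[NSW85] A. Nagel, E. Stein, S. Wainger, Balls and metrics defined by vector fields I, *Acta Math.* 155 (1985).

[RS14] T. Rajala, K.-T. Sturm, Non-branching geodesics and optimal maps in strong $CD(K,\infty)$-spaces, *Calc. Var. Partial Differential Equations* 50 (2014).

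[Ri23] L. Rifford, Subdifferentials and minimizing Sard conjecture in sub-Riemannian geometry, *J. Éc. polytech. Math.* 10 (2023).

[RSS26] T. Rossi, A. J. A. Schiavoni Piazza, A. Socionovo, Interior singularity and branching of geodesics in real-analytic sub-Riemannian manifolds, arXiv:2603.23068.

[Vi08] C. Villani, *Optimal Transport, Old and New*, Springer, 2008.
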